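\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\frakg}{\mathfrak{g}}
\newcommand{\std}{\mathrm{std}}
\newcommand{\can}{\mathrm{can}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\Imag}{Im}

\title{The conifold and unknotted Lagrangian spheres\\
in closed symplectic six-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We construct a closed symplectic six-manifold containing a Lagrangian
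sphere which bounds a smoothly embedded four-ball, answering a question of
Smith and Thomas. The Dehn twist along this sphere is smoothly isotopic to
the identity.
\end{abstract}

\section{Introduction}

Lagrangian 3-spheres are the symplectic counterparts of ordinary double
points on threefolds. They are the input for two basic operations on
symplectic six-manifolds, the Dehn twist and the conifold transition
\cite{STY}. A Darboux ball contains no such sphere, by a theorem of Gromov
\cite{Gro85}. On the other hand, Muller \cite{Mul} found a symplectic form
on $\bR^6$ which does admit one (see also \cite{Mur}).

We call a 3-sphere in a six-manifold {\em unknotted} if it bounds a smoothly
embedded 4-ball. Smith and Thomas \cite[Section 4]{ST} raised the question
of whether a Lagrangian sphere in a {\em closed} symplectic six-manifold can
be unknotted, noting that any obstruction would have to be global.
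Null-homologous Lagrangian spheres are well known. The basic example is the
graph of the Hopf map in the product of a ball and $\bP^1$ \cite{ALP}, which
Corti and Smith \cite{CS} used to exhibit a Lagrangian sphere that is not an
algebraic vanishing cycle. This graph is not null-homotopic, and the later
examples of Greer \cite{Gre} are not null-homologous. To our knowledge, no
unknotted example was known.

\begin{theorem} \label{th:main}
There is a closed symplectic six-manifold $X$ containing an unknotted
Lagrangian sphere $S$.
\end{theorem}

The construction can be related to the description of the conifold
\begin{align} \label{eq:conifold}
 \{ (u_1, v_1, u_2, v_2) \in \bC^4 \mid u_1 v_1 = u_2 v_2 \}
\end{align}
on which Chan, Pomerleano and Ueda \cite{CPU} base their proof of
homological mirror symmetry. The conifold and its smoothing are fiber
products of two conic fibrations, which can be treated one at a time, and
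the vanishing sphere is the fiber product of two thimbles
(cf.~also \cite{STY,ST}).

The singular fiber of \eqref{eq:conifold} contains the plane
$\{ v_1 = v_2 = 0 \}$, the product of a line from each conic. In the
smoothing $T^*S^3$, this plane becomes a half-cylinder bounded by the
zero-section $S$. We replace the two lines successively by closed surfaces
$\Sigma_1$ and $\Sigma_2$ of large genus, keeping the symplectic form exact
and the boundary convex. The sphere $S$ then bounds the complement $N^\circ$
of a ball in $N = \Sigma_1 \times \Sigma_2$. Starting from $\bC^3$ instead
of the conifold, one obtains a second Liouville domain, which contains all
of $N$. Weinstein handles joining the two domains make the two copies of
$\partial N^\circ$ isotopic, and the second copy bounds a ball.

This also determines the normal framing of $S$, which has consequences for
both operations mentioned above.

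\begin{theorem} \label{th:twist}
One can choose $X$ and $S$ so that $S$ is already unknotted in a simply
connected Liouville domain $W' \subset X$, and the Dehn twist $\tau_S$ is
isotopic to the identity through compactly supported diffeomorphisms of
$\Int W'$. It has infinite order in the compactly supported symplectic
mapping class group of $W'$.
\end{theorem}

The last assertion holds for every Dehn twist in a Liouville domain by
\cite{BGZ}; the new point is smooth triviality.

\begin{theorem} \label{th:transition}
For the same $X$ and $S$, one of the two symplectic conifold transitions of
$X$ along $S$ is diffeomorphic to $X \# (S^2 \times S^4)$.
\end{theorem}

In particular, the hard Lefschetz property fails for every class in the
second cohomology of this transition, as anticipated in \cite{ST}.

Combined with an $h$-principle of Casals, Pancholi and Presas \cite{CPP},
the construction applies to an arbitrary 3-sphere in a convex boundary.

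\begin{theorem} \label{th:general}
Let $W$ be a six-dimensional Liouville domain and
$\Gamma \subset \partial W$ a smoothly embedded 3-sphere. Then $W$ is a
Liouville subdomain of a Liouville domain in whose interior $\Gamma$ is
unknotted.
\end{theorem}

This extends Theorem \ref{th:main} to all the 3-manifolds for which it can
make sense.

\begin{theorem} \label{th:3mfd}
A closed connected 3-manifold $L$ has a Lagrangian embedding into a closed
symplectic six-manifold, with image in an open set diffeomorphic to $\bR^6$,
if and only if $TL \otimes \bC$ is trivial. In particular, this holds for
every orientable $L$.
\end{theorem}

Section \ref{sc:conifold} introduces coordinates near the plane in the
conifold. Section \ref{sc:product} constructs Liouville forms on products
with closed surfaces, and Section \ref{sc:closing} uses them to close up the
plane. Theorem \ref{th:main} is proved in Section \ref{sc:unknot},
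Theorems \ref{th:twist} and \ref{th:transition} in Section \ref{sc:twist},
and Theorems \ref{th:general} and \ref{th:3mfd} in Section \ref{sc:other}.
The appendix contains the differential topology needed in
Section \ref{sc:unknot}.

\section{A chart on the conifold} \label{sc:conifold}

A {\em Liouville domain} $(W, \lambda)$ is a compact manifold with a
one-form such that $d\lambda$ is symplectic and the vector field $\zeta$
defined by $\iota_\zeta d\lambda = \lambda$ is outward transverse to
$\partial W$. In the completion $\widehat W$, the flow lines of $\zeta$
through $\partial W$ form a copy of the symplectization of $\partial W$,
whose complement is the compact {\em skeleton}. We write
$\lambda_\bC = \frac12 (x\,dy - y\,dx)$ for the standard Liouville form on
$\bC$, and $\lambda_\std$ for the sum of three copies of it on
$\bC^3 = \bC^2 \times \bC$. For $\kappa > 0$, set
$$
 O_\kappa = \{ (a, w) \in \bC^2 \times \bC \mid |w| < \kappa |a| \}.
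$$

\begin{definition}
A {\em conical chart} on a six-dimensional Liouville domain $(W, \lambda)$
is an embedding $\Phi$ of some $O_\kappa$ into the symplectization of
$\partial W$ such that $\Phi^* \lambda = \lambda_\std$. Its {\em plane} is
the image of $\{ w = 0 \}$.
\end{definition}

A conical chart intertwines the Liouville flows, so its plane meets
$\partial W$ in a 3-sphere.

As in \cite[Section 5]{CPU}, the conifold \eqref{eq:conifold} is the
quotient of $\bC^4$ by $\bC^\times$ acting with weights $(1,1,-1,-1)$, by
the map
$$
 (s, t, w, v) \mapsto (u_1, v_1, u_2, v_2) = (sv, tw, tv, sw).
$$
Equivalently, it is the quotient of $\{ |s|^2 + |t|^2 = |w|^2 + |v|^2 \}$ by
$U(1)$. Requiring $v$ to be real and positive identifies the locus
$\{ v \ne 0 \}$ with $O_1$, where $a = (s,t)$. The plane
$\{ v_1 = v_2 = 0 \}$ becomes $\{ w = 0 \}$, and $s$ and $t$ are coordinates
on its two lines.

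To transfer this chart to the smoothing, identify $\bC^2$ with the
quaternions $\bH$ by $a = s + jt$, so that the complex structure is right
multiplication by $i$. Let $S^3 \subset \bH$ be the unit sphere, and write
\begin{align} \label{eq:lie}
 T^*S^3 = S^3 \times \Imag \bH, \qquad
 \lambda_\can = \tfrac12 \la q m, dq \ra
\end{align}
in coordinates $(q, m)$. We refer to the resulting trivialization of the
normal bundle of the zero-section as the {\em Lie framing}.

\begin{lemma} \label{lm:chart}
For $(a, w) \in O_1$, set $v = (|a|^2 - |w|^2)^{1/2}$ and
$b = \bar w + j v$. Then
$$
 \Phi(a, w) = (a b^{-1}, \ b i \bar b)
$$
is a conical chart on the disc bundle in $T^*S^3$. On its plane one has
\begin{align} \label{eq:plane}
 \Phi(r q j, 0) = (q, -r^2 i), \qquad q \in S^3, \ r > 0.
\end{align}
\end{lemma}

\begin{proof}
Since $|a| = |b|$, the map $(a, w) \mapsto (q, b)$ with $q = ab^{-1}$ is a
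diffeomorphism from $O_1$ to $S^3 \times (\bC + j \bR_{>0})$. The Hopf map
$b \mapsto b i \bar b$ is the quotient of $\bH \setminus 0$ by the right
action of $U(1)$, and it maps the slice $\bC + j \bR_{>0}$ diffeomorphically
onto $\Imag \bH \setminus \bR_{\ge 0}\, i$. Hence $\Phi$ is an embedding
into the complement of the zero-section. Since $v$ is real and conjugation
reverses the sign of $\lambda_\bC$, one has
$$
 2 \lambda_\std = \la a i, da \ra - \la b i, db \ra
  = \la q b i, (dq) b \ra = \la q b i \bar b, dq \ra,
$$
where we substituted $a = qb$. This is $2 \Phi^* \lambda_\can$. Finally,
$w = 0$ gives $b = j|a|$, and \eqref{eq:plane} follows.
\end{proof}

\section{Liouville forms on products with closed surfaces}
 \label{sc:product}

Let $D(R) \subset \bC$ and $B(R) \subset \bC^2$ be the closed disc and the
closed ball of radius $R$, and put $D = D(1)$. The following proposition
closes up one line.

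\begin{proposition} \label{pr:product}
Let $(Z, \lambda_Z)$ be a Liouville domain of dimension $2n \ge 2$, and let
$R > 0$. There exist a closed connected oriented surface $\Sigma$, a
one-form $\lambda$ making $\Sigma \times Z$ a Liouville domain, and an
embedding
$$
 \iota : D(R) \times Z \to \Sigma \times Z
$$
which commutes with the projections to $Z$ and satisfies
$\iota^* \lambda = \lambda_\bC + \lambda_Z$.
\end{proposition}

The proof uses the genus of $\Sigma$ to produce a Hamiltonian connection of
positive curvature. This mechanism is familiar from the Milnor--Wood
inequality for contact structures \cite{Gir} and from work on commutator
length \cite{Ent}. Terms like the leading one in \eqref{eq:K} below appear
in Bourgeois' construction of contact structures \cite{Bou}, which also
passes to higher genus by branched covers, and in an observation of
Polterovich used in \cite{Gut}.

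Put $\omega_Z = d \lambda_Z$, and normalize the Poisson bracket by
$$
 \{ f, g \} \, \omega_Z^n = n \, df \wedge dg \wedge \omega_Z^{n-1}.
$$
Let $\zeta$ be the Liouville vector field of $Z$, and let $\frakg$ be the
space of smooth functions $f$ on $Z$ such that $\zeta f = f$ near
$\partial Z$. It is closed under the Poisson bracket, since
$\mathcal{L}_\zeta \omega_Z = \omega_Z$.

\begin{lemma} \label{lm:bracket}
There are $f_1, g_1, \ldots, f_l, g_l \in \frakg$ such that
$G = \sum_{k=1}^l \{ f_k, g_k \}$ is positive everywhere on $Z$.
\end{lemma}

\begin{proof}
Let $r$ be the collar coordinate with $\zeta = r \partial_r$ and $r = 1$ on
$\partial Z$. The space $\frakg$ contains all functions supported in the
interior, as well as cut-offs of the functions $r u$ for
$u \in C^\infty(\partial Z)$. By compactness, we can find
$g_1, \ldots, g_l \in \frakg$ whose differentials span every cotangent space
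of $Z$.

Choose a positive function $\varphi$ on $Z$ which equals $r$ near
$\partial Z$, is a non-decreasing function of $r$ on the collar, and is
constant elsewhere. At each point of $Z$, let $(f_1, \ldots, f_l) \in \bR^l$
be the solution of least Euclidean norm to
$$
 \sum_k f_k \, dg_k = \varphi \lambda_Z.
$$
The functions $f_k$ are smooth, as the linear system has constant rank. Near
$\partial Z$, the time $t$ flow of $\zeta$ multiplies each $dg_k$ by $e^t$
and $\varphi \lambda_Z$ by $e^{2t}$. It therefore multiplies $f_k$ by $e^t$,
so that $f_k \in \frakg$. Now
$$
 G \, \omega_Z^n = n \, d(\varphi \lambda_Z) \wedge \omega_Z^{n-1}
  = (\zeta \varphi + n \varphi) \, \omega_Z^n,
$$
and $\zeta \varphi + n \varphi > 0$.
\end{proof}

By a {\em connection} on an oriented surface $\Sigma$ we mean an element
$K \in \frakg \otimes \Omega^1(\Sigma)$, regarded as a one-form on
$\Sigma \times Z$. If $K = K_1 dx_1 + K_2 dx_2$ in local coordinates on
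$\Sigma$, then its {\em curvature} is
$$
 \Theta(K) = \left( \frac{\partial K_2}{\partial x_1}
  - \frac{\partial K_1}{\partial x_2} - \{ K_1, K_2 \} \right)
  dx_1 \wedge dx_2.
$$

\begin{lemma} \label{lm:curvature}
If $\Sigma$ is closed and $\Theta(K)$ is positive at every point of
$\Sigma \times Z$, then $(\Sigma \times Z, \lambda_Z + K)$ is a Liouville
domain.
\end{lemma}

\begin{proof}
Put $\lambda = \lambda_Z + K$, and write $d_Z$ for the differential along
$Z$. Then
$$
 d \lambda = \omega_Z + d_Z K_1 \wedge dx_1 + d_Z K_2 \wedge dx_2
  + \left( \frac{\partial K_2}{\partial x_1}
  - \frac{\partial K_1}{\partial x_2} \right) dx_1 \wedge dx_2,
$$
so that $(d\lambda)^{n+1} = (n+1) \, \Theta(K) \wedge \omega_Z^n$ is a
volume form. Regard $\zeta$ as a vector field on $\Sigma \times Z$. Near the
boundary one has $\mathcal{L}_\zeta \lambda = \lambda$ and
$\lambda(\zeta) = 0$. Hence $\zeta$ is the Liouville vector field of
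$\lambda$ there, and it points outward.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:product}]
Take $f_k$, $g_k$ and $G$ from Lemma \ref{lm:bracket}. Let $\Sigma_0$ be a
closed surface of genus $l$ with an area form $\mu$ of total area one.
Choose $l$ disjoint one-holed tori in $\Sigma_0$, and closed one-forms
$\alpha_k$ and $\beta_k$ supported in the $k$-th of them with
$\int \alpha_k \wedge \beta_k = 1$. There are one-forms $\eta_k$ on
$\Sigma_0$ such that
$$
 d \eta_k = \mu - \alpha_k \wedge \beta_k.
$$
Away from the tori, choose two disjoint discs, each identified with
$D(\delta)$ in such a way that $\mu = d \lambda_\bC$. After adding exact
forms, we may assume that $\eta_k = \lambda_\bC$ on both discs. Set
\begin{align} \label{eq:K}
 K = \epsilon \sum_k (g_k \alpha_k + f_k \beta_k)
  + \epsilon^2 \sum_k \{ f_k, g_k \} \eta_k.
\end{align}
The forms $\alpha_k$ and $\beta_k$ are closed, and their supports are
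disjoint for different $k$. It follows that
$$
 \Theta(K)
  = \epsilon^2 \sum_k \{ f_k, g_k \} (\alpha_k \wedge \beta_k + d \eta_k)
   + O(\epsilon^3)
  = \epsilon^2 G \mu + O(\epsilon^3)
$$
uniformly on $\Sigma_0 \times Z$. Fix $\epsilon > 0$ so small that
$\Theta(K)$ is positive. Over the two discs one has
$K = \epsilon^2 G \lambda_\bC$.

Let $\Sigma \to \Sigma_0$ be a cyclic cover of degree $d$, totally ramified
over the centers of the two discs and unramified elsewhere. We give $\Sigma$
the smooth structure in which the preimage of either disc is
$D(\delta \sqrt{d})$, with covering map
$$
 (\rho, \theta) \mapsto (\rho / \sqrt{d}, \ d \cdot \theta)
$$
in polar coordinates. This map preserves $\lambda_\bC$ away from the origin.
The pull-back of $K$ therefore extends smoothly over the ramification
points, and is given by $\epsilon^2 G \lambda_\bC$ on $D(\delta \sqrt{d})$.
Its curvature is positive everywhere, so Lemma \ref{lm:curvature} gives a
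Liouville form $\lambda$ on $\Sigma \times Z$. If $d$ is large, then
$$
 \iota(s, z) = \left( \frac{s}{\epsilon \sqrt{G(z)}}, \ z \right)
$$
maps $D(R) \times Z$ into $D(\delta \sqrt{d}) \times Z$, and
$\iota^* (\epsilon^2 G \lambda_\bC + \lambda_Z) = \lambda_\bC + \lambda_Z$.
\end{proof}

We now close up both lines.

\begin{proposition} \label{pr:Q}
For every $R > 0$, there exist a product $N = \Sigma_1 \times \Sigma_2$ of
closed connected oriented surfaces, a smooth embedding $B(R) \subset N$, and
a one-form making $Q = N \times D$ a Liouville domain, whose restriction to
$B(R) \times D$ is $\lambda_\std$.
\end{proposition}

\begin{proof}
Apply Proposition \ref{pr:product} first to $(D, \lambda_\bC)$, and then to
the resulting domain $\Sigma_2 \times D$. This gives a Liouville form on
$N \times D$ and an embedding of $D(R) \times D(R) \times D$ over $D$ which
pulls it back to $\lambda_\std$. By restriction we get a family of
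embeddings $B(R) \to N$ parametrized by $D$. Since $D$ is contractible, the
isotopy extension theorem with parameters gives a diffeomorphism of
$N \times D$ over $D$ which makes this family constant.
\end{proof}

\section{Closing up the plane} \label{sc:closing}

Let $W$ be a six-dimensional Liouville domain with a conical chart, which we
use to identify $O_\kappa$ with an open subset of $\widehat W$. Choose a
smooth function $F \ge 0$ on the symplectization of $\partial W$ such that
\begin{itemize}
\item $\zeta F = F$,
\item $F = |w|^2$ on $O_{\kappa/2}$, and
\item $F$ vanishes only on the plane of the chart.
\end{itemize}
Such a function is obtained by choosing its restriction to $\partial W$. We
extend it continuously by zero over the skeleton. Then $U = \{ F \le 1 \}$
is a neighborhood of the skeleton with smooth boundary, along which $\zeta$
points outward.

Fix $R > 2/\kappa$. The set
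$$
 E = \{ (a, w) \mid |a| > R, \ |w| \le 1 \} \subset O_{\kappa/2}
$$
is open in $U$. Its complement in $U$ is compact, because outside
$O_{\kappa/2}$ the function $F$ is bounded below by a positive multiple of
the radial coordinate of the symplectization.

Let $Q = N \times D$ be given by Proposition \ref{pr:Q} for the radius
$R + 1$, and put $N^\circ = N \setminus \Int B(R)$. The hypersurface
$\partial B(R) \times D$ lies in both $U$ and $Q$, and both Liouville forms
are equal to $\lambda_\std$ near it. Hence
\begin{align} \label{eq:V}
 V = (U \setminus E) \cup_{\partial B(R) \times D} (N^\circ \times D)
\end{align}
is a Liouville domain. It has the following properties:
\begin{itemize}
\item Its interior contains a neighborhood of the skeleton of $W$, and the
part $\{ 0 < |a| \le R, \ w = 0 \}$ of the plane.
\item Both $V$ and $Q$ contain a copy of $N^\circ \times D$, with
$N^\circ \times \partial D$ in the boundary. The two inclusions
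$$
 e : N^\circ \times D \to V, \qquad e' : N^\circ \times D \to Q
$$
induce the same symplectic form on $N^\circ \times D$.
\end{itemize}

\section{Unknotting by Weinstein handles} \label{sc:unknot}

The sphere $e'(\partial N^\circ \times 0)$ bounds the ball $B(R) \times 0$
in $Q$. We compare it with $e(\partial N^\circ \times 0)$ after attaching
Weinstein handles \cite{Wei}. Recall that such a handle can be attached to a
Liouville domain along any isotropic sphere in the boundary with a
trivialization of its conformal symplectic normal bundle, and that the
result is a Liouville domain containing the original one.

\begin{proposition} \label{pr:handles}
There is a Liouville domain $W'$, obtained from $V \sqcup Q$ by attaching
Weinstein handles, and a diffeomorphism $h$ of $W'$ supported in the
interior, such that $h \circ e = e'$ near $\partial N^\circ \times 0$. Both
$e$ and $e'$ induce the trivial map to $\pi_1(W')$.
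\end{proposition}

\begin{proof}
Take a collar of the component of $\partial V$ containing
$e(N^\circ \times \partial D)$, and a collar of $\partial Q$. All handles
will be attached on top of these collars, and we write $P$ for the interior
of the union of the collars and the handles.

First join the two collars by a 1-handle. Every loop in a contact 5-manifold
is homotopic to an embedded isotropic circle, whose conformal symplectic
normal bundle is trivial. Attach 2-handles along disjoint isotropic circles
representing generators of the fundamental group of the outer boundary. Then
$P$ and its outer boundary are simply connected.

Next attach one more 2-handle, along a contractible isotropic circle. Since
$\pi_1(U(1)) \to \pi_1(SO(4))$ is surjective, both smooth framings of this
circle are available. We choose the one for which the core, together with a
null-homotopy of the circle, is a sphere on which $w_2$ is non-zero. Thus
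$P$ is not spin. Let $(M^5, \xi)$ be the outer boundary at this stage. It is
still simply connected.

For $x \in H_2(N^\circ; \bZ)$, the class $e_* x - e'_* x$ is represented by
a 2-cycle in the two copies of $N^\circ \times \{ 1 \}$. By general
position, we can move this cycle off the attaching spheres used so far,
which have dimension at most one. The class therefore comes from $M^5$, and
by the Hurewicz theorem it is represented by a map $f : S^2 \to M^5$. Since
$e$ and $e'$ induce the same symplectic form, $c_1$ vanishes on this class.
Hence $f^* \xi$ is trivial, and so isomorphic to $TS^2 \otimes \bC$.

By Gromov's $h$-principle for Legendrian immersions, such an isomorphism
implies that $f$ is homotopic to a Legendrian immersion, and a generic
Legendrian immersion is an embedding (see \cite{Gro86} and
\cite[Chapter 7]{CE}). Let $x$ run over a finite set of generators, and
attach 3-handles along the resulting Legendrian link. This defines $W'$.

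The manifold $P$ is now simply connected and not spin. For a small square
$D' \subset \Int D$ close to the point $1$, the maps $e$ and $e'$ restrict
to orientation-preserving embeddings $N^\circ \times D' \to P$ which agree
on $H_2$. The standard generators of
$\pi_1(N^\circ) = \pi_1(\Sigma_1) \times \pi_1(\Sigma_2)$ form a basis of
$H_1(N^\circ; \bZ)$. Proposition \ref{pr:isotopy} therefore gives a
compactly supported diffeomorphism of $P$ which carries $e$ to $e'$ near
$\partial N^\circ \times \{ w_0 \}$, where $w_0$ is the center of $D'$.
Translating a small neighborhood of $0$ to $w_0$ inside $\Int D$ gives
isotopies in both copies of $N^\circ \times D$, and these extend to ambient
isotopies. Composing with them, we obtain $h$.
\end{proof}

We apply this to $T^*S^3$, keeping track of the framing.

\begin{proposition} \label{pr:framed}
There is a simply connected Liouville domain $W'$ which contains a
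neighborhood of the zero-section $S \subset T^*S^3$, and a smooth embedding
$$
 \psi : \bH \times \bR^2 \to \Int W'
$$
such that $\psi(q, 0) = (q, 0) \in S$ for $q \in S^3$. Up to homotopy and a
constant change of basis, $\psi$ carries the standard framing of
$S^3 \times 0$, given by the radial vector and a basis of $\bR^2$, to the
Lie framing of $S$.
\end{proposition}

\begin{proof}
Let $W'$ and $h$ be obtained from the chart in Lemma \ref{lm:chart}. In this
case we can take $F = \frac12 (|m| + \la m, i \ra)$, which equals $|w|^2$ on
all of $O_1$. Then $U \setminus E$ is the product of $S^3$ and a convex body
in $\Imag \bH$. Hence $\pi_1(V)$, like $\pi_1(Q)$, is generated by
$\pi_1(N^\circ)$, and $W'$ is simply connected.

By \eqref{eq:plane}, the spheres $S^3 \times \{ -t i \}$ for
$0 \le t \le R^2$ lie in $\Int V$, and the last of them is
$e(\partial N^\circ \times 0)$. By isotopy extension, there is a
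diffeomorphism $g$ of $W'$ which is given near $S$ by
$(q, m) \mapsto (q, m - R^2 i)$. The composite $h \circ g$ sends
$(q, 0) \in S$ to $(R q j, 0) \in B(R+1) \times D \subset Q$. Its
differential sends the constant normal vector $-i$ to a positive multiple of
the radial vector.

Define $\psi$ by restricting $(h \circ g)^{-1}$ to the interior of
$B(R+1) \times D$, and reparametrizing by right multiplication by $j$ and by
radial diffeomorphisms of the two factors. The two framings in question
share one vector, up to a positive factor. The remaining two vectors differ,
modulo the first, by a map $S^3 \to GL_2(\bR)$, which is homotopic to a
constant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
The sphere $S$ in Proposition \ref{pr:framed} is Lagrangian, and it bounds
the image under $\psi$ of the unit ball in $\bH \times 0$. By a theorem of
Conway and Etnyre \cite{CoE} and of Lazarev \cite{Laz}, every closed
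co-oriented contact manifold is the concave boundary of a compact symplectic
manifold. Take such a cap for $\partial W'$. After multiplying its
symplectic form by a large constant, we can glue it to $W'$ along a piece of
the symplectization. The result is a closed symplectic manifold $X$
containing $W'$.
\end{proof}

\begin{remark}
The class of $N \times 0 \subset Q$ is non-zero in $H_4(W'; \bZ)$, since
only handles of index at most three were attached. Thus $W'$ is not a
Weinstein domain. We make no claim that $X$ can be chosen to be K\"ahler.
\end{remark}

\section{Dehn twists and conifold transitions} \label{sc:twist}

Throughout this section, $S \subset W' \subset X$ and $\psi$ are as in the
proof of Theorem \ref{th:main}.

\begin{proof}[Proof of Theorem \ref{th:twist}]
Let $B^6$ be the image under $\psi$ of the closed ball of radius two, and
take $\tau_S$ to be supported in its interior. A diffeomorphism of $B^6$
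which is the identity near the boundary determines a homotopy 7-sphere,
namely the open book with this monodromy. By the $h$-cobordism theorem and
Cerf's theorem \cite{Cer}, this gives an isomorphism from the group of
isotopy classes of such diffeomorphisms to the group $\Theta_7$ of homotopy
spheres. It suffices to show that the open book of $\tau_S$ is the standard
sphere.

By the handle description of a Lefschetz critical point \cite{Kas}, this
open book is the boundary of the manifold obtained from $B^6 \times D^2$ by
attaching a 4-handle along $S \times \{ 1 \}$. The normal bundle of the
attaching sphere is $TS^3 \oplus \bR = S^3 \times \bH$, and the handle is
attached with the constant framing of $\bH$.

By Proposition \ref{pr:framed}, the attaching sphere is the standard unknot
in $\partial (B^6 \times D^2) = S^7$. Up to homotopy and a constant change
of basis, its standard framing is $(q, qi, qj, qk)$. The two framings
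therefore differ by left multiplication by $q$, and the handlebody is the
disc bundle of the quaternionic Hopf bundle over $S^4$. Its boundary is the
standard $S^7$, so $\tau_S$ is smoothly isotopic to the identity inside
$B^6$.

Barth, Geiges and Zehmisch \cite[Theorem 1.4]{BGZ} show that, on a Liouville
manifold of dimension at least four, a non-empty product of right-handed
Dehn twists is never isotopic to the identity through compactly supported
symplectomorphisms. This gives the last assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:transition}]
Since $S$ is null-homologous, both conifold transitions along $S$ carry
symplectic forms; see \cite{STY} and \cite[Section 4]{ST}. To identify one
of them, write the conifold as
$$
 \{ y + \sqrt{-1}\, y' \in \bH \otimes_\bR \bC \mid
  |y| = |y'|, \ \la y, y' \ra = 0 \}.
$$
Its smooth part is identified with $T^*S^3 \setminus S$ by taking
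$q = y / |y|$ and a covector proportional to $y'$. One of the two small
resolutions is the map from $\bH \times S^2$ given by
$(y, u) \mapsto y + \sqrt{-1}\, y u$, where $S^2 \subset \Imag \bH$ is the
unit sphere. In the coordinates \eqref{eq:lie}, the vector $u$ is $m / |m|$
up to sign. The corresponding transition is thus the surgery on $S$ with the
Lie framing. By Proposition \ref{pr:framed}, this is the surgery on an
unknot with its standard framing, which produces $X \# (S^2 \times S^4)$.
\end{proof}

\section{Other 3-manifolds} \label{sc:other}

Sections \ref{sc:product} and \ref{sc:closing} and
Proposition \ref{pr:handles} use nothing about the conifold except a conical
chart. Such charts are abundant by the following result.

\begin{theorem}[\cite{CPP}] \label{th:cpp}
Let $f$ be a smooth embedding of a closed contact 3-manifold
$(\Gamma, \xi_\Gamma)$ into a contact 5-manifold $(M, \xi)$. Suppose that
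$df$ is homotopic, through injective bundle maps covering $f$, to a map $A$
such that $A^{-1}(\xi) = \xi_\Gamma$ and $A|_{\xi_\Gamma}$ is conformally
symplectic. Then $f$ is isotopic to a contact embedding.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{th:general}]
Give $\Gamma \cong S^3$ the standard contact structure. Complex vector
bundles on $S^3$ are trivial, so the contact structures give trivializations
$T\Gamma \cong \bC \oplus \bR$ and
$T \partial W|_\Gamma \cong \bC^2 \oplus \bR$. Homotopy classes of injective
bundle maps then correspond to elements of $\pi_3(SO(5)/SO(2))$. Both maps
in
$$
 \pi_3(SU(2)) \to \pi_3(SO(5)) \to \pi_3(SO(5)/SO(2))
$$
are isomorphisms. Hence every class contains a map $A$ as in
Theorem \ref{th:cpp}, and after an isotopy we may assume that $\Gamma$ is a
standard contact sphere.

The conformal symplectic normal bundle of $\Gamma$ is trivial. By the
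neighborhood theorem for contact submanifolds \cite[Section 2.5]{Gei}, a
neighborhood of $\Gamma$ is contactomorphic to a neighborhood of
$\{ w = 0 \}$ in the unit sphere of $\bC^3$. Passing to symplectizations, we
obtain a conical chart whose plane meets $\partial W$ in $\Gamma$.

Let $W'$ be the domain given by Proposition \ref{pr:handles}. For large $t$,
the time $-t$ Liouville flow carries $W$ into $\Int V$, and carries $\Gamma$
to a star-shaped hypersurface in the plane. The latter is isotopic to
$e(\partial N^\circ \times 0)$, which bounds the ball
$h^{-1}(B(R) \times 0)$. Multiplying the Liouville form of $W'$ by $e^t$
makes $W$ a Liouville subdomain.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:3mfd}]
The tangent bundle of a symplectic manifold restricts to $TL \otimes \bC$ on
a Lagrangian submanifold $L$. If $L$ lies in a contractible open set, then
this bundle is trivial.

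Conversely, assume that $TL \otimes \bC$ is trivial. Eliashberg, Ganatra and
Lazarev \cite[Theorem 4.7]{EGL} construct a Weinstein domain $W$,
diffeomorphic to the disc bundle $S^3 \times D^3$ of $T^*S^3$, which
contains $L$ as an exact Lagrangian submanifold. Apply
Theorem \ref{th:general} to $\Gamma = S^3 \times \{ p \}$ with
$p \in \partial D^3$, and cap off the resulting domain as in the proof of
Theorem \ref{th:main}. The core $S^3 \times 0$ is isotopic to $\Gamma$, so
it is unknotted and lies in an open set diffeomorphic to $\bR^6$. An ambient
isotopy shrinking $D^3$ carries $W$ into this open set. The preimage of the
open set under this isotopy contains $L$.
\end{proof}

\begin{remark}
Theorem \ref{th:main} has no analogue for spheres of dimension
$n \ne 1, 3$. Any almost complex structure on $\bR^{2n}$ is homotopic to a
constant one. A Lagrangian $S^n$ for a symplectic form on $\bR^{2n}$ thus
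gives a formal totally real embedding into $\bC^n$, and hence a genuine one
by Gromov's $h$-principle. These exist only for $n = 1$ and $n = 3$
\cite{Gro86,Aud}.
\end{remark}

\appendix

\section{Isotopies of thickened four-manifolds}

Put $I = [-1, 1]$. Homology is taken with integer coefficients, and corners
are rounded where necessary.

\begin{proposition} \label{pr:isotopy}
Let $M$ be a compact connected oriented 4-manifold with boundary $S^3$.
Assume that $H_1(M)$ is free and has a basis represented by loops which
generate $\pi_1(M)$. Let $P$ be a simply connected oriented 6-manifold
without boundary which is not spin. If $e, e' : M \times I^2 \to P$ are
orientation-preserving embeddings which induce the same map on $H_2$, then
there is a compactly supported diffeomorphism $h$ of $P$ such that
$h \circ e = e'$ near $\partial M \times 0$.
\end{proposition}

We first treat thickenings of simply connected manifolds.

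\begin{lemma} \label{lm:handlebody}
Let $M'$ be a compact simply connected 4-manifold with boundary $S^3$. Two
orientation-preserving embeddings of $M' \times I^2$ into $P$ which induce
the same map on $H_2$ are ambient isotopic.
\end{lemma}

\begin{proof}
The manifold $M' \times I^2$ and its boundary are simply connected, and its
reduced homology is free and concentrated in degree two. Represent a basis
of $H_2$ by disjoint embedded spheres, join them by a tree of arcs, and let
$H$ be a regular neighborhood of the union. By general position and
excision, the complement of $\Int H$ is a simply connected $h$-cobordism of
dimension six, hence a product. So $M' \times I^2$ is diffeomorphic to $H$,
which consists of one 0-handle and some 2-handles.

By the disc theorem, we may assume that the two embeddings agree near the
0-handle. The two images of the core of each 2-handle differ by a class in
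$\pi_2(P \setminus \Int D^6) = H_2(P)$, which is zero by assumption. The two
collections of core discs are therefore homotopic relative to the boundary.
Since $6 \ge 2 \cdot 2 + 2$, they are isotopic by general position. Once the
cores agree, the two trivializations of each normal bundle differ by an
element of $\pi_2(SO(4)) = 0$. The lemma follows from the uniqueness of
tubular neighborhoods and isotopy extension.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:isotopy}]
Choose disjoint circles $c_k \subset \Int M$ representing the given loops.
Let $A$ be obtained from $M \times I$ by attaching 5-dimensional 2-handles
along the circles $c_k \times \{ 1 \}$, with any framings. Then
$T = A \times I$ is obtained from $M \times I^2$ by attaching 2-handles.

We claim that $e$ extends to an embedding of $T$. The manifold
$M \times I^2$ has a handle decomposition with handles of index at most
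three. By general position, the complement of the interior of its image is
simply connected. Since $P$ is simply connected and not spin, this
complement also contains an embedded 2-sphere with non-trivial normal
bundle. The attaching circles thus bound disjoint embedded discs in the
complement. Each disc induces one of the two framings of its boundary
circle, and taking a connected sum with the above sphere switches the two.
We can therefore arrange that the discs induce the framings used to define
$T$, and make them disjoint again by general position. Their tubular
neighborhoods give the extension. The same argument applies to $e'$.

The classes of the $c_k$ are linearly independent in $H_1(M)$, so
$H_2(M \times I^2) \to H_2(T)$ is surjective. Hence the two extensions
induce the same map on $H_2(T)$.

The upper boundary of $A$ is the result $M'$ of surgery on $M$ along the
$c_k$, which is simply connected. Push it into $A$ so that it coincides with
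$M \times 0$ near $\partial M$. It then has a neighborhood
$M' \times I^2$ in $T$ which contains a neighborhood of
$\partial M \times 0$ in $M \times I^2$. Applying Lemma \ref{lm:handlebody}
to the restrictions of the two extensions gives $h$.
\end{proof}

\end{document}
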